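\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cV}{{\cal V}}
\newcommand{\Lie}{\pounds}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{An exponential instability criterion for rotating black branes and ultraspinning black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hollands and Wald have shown that thermodynamically unstable vacuum black branes carry perturbations of negative energy. Prabhu and Wald have shown that negative energy forces exponential growth, provided that the perturbation is the time derivative of another. We obtain exponential growth without this range condition. One energy calculation uses the relation between the moment of instability and the generalized zero mode that Zumbrun used against a similar obstruction in Korteweg's model. Every sufficiently long brane over a stationary, $t$--$\varphi$ symmetric, asymptotically flat vacuum black hole is shown to be linearly unstable. This proves the Gubser--Mitra conjecture for these branes, among them the Kerr string for all $|a|\le M$. We deduce that singly spinning Myers--Perry black holes in each dimension $D\ge6$ are linearly unstable at large spin, as conjectured by Emparan and Myers. The data are smooth and compactly supported, and the growth occurs on a fixed compact set in every gauge.
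\end{abstract}

\section{Introduction}\label{s1}

We study the linearized stability of stationary vacuum metrics
\begin{equation}\label{metric}
g=-N^2dt^2+\gamma_{ab}(dx^a+\beta^adt)(dx^b+\beta^bdt)
\end{equation}
on $\RR\times\Sigma$. Here $\Sigma$ is connected, of dimension $d\ge3$, the coefficients are smooth and independent of $t$, and $N$ is positive and bounded. Let $K=-(2N)^{-1}\Lie_\beta\gamma$ be the second fundamental form of the slices. We call \eqref{metric} a \emph{black hole} if the following hold.

\begin{itemize}
\item[(H1)] A torus $\TT$, possibly trivial, acts on $\Sigma$ with generators $\phi_A$ and preserves $\gamma$ and $N$. The shift is $\beta=\beta^A\phi_A$, with smooth invariant $\beta^A$. Off finitely many closed invariant submanifolds of codimension at least two (the axes), $\Sigma$ is a product $Z\times\TT$ with
$\gamma=\gamma_Z+\gamma_{AB}\,d\varphi^Ad\varphi^B$.
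The map $\varphi\mapsto-\varphi$ extends to a diffeomorphism $\iota$ of $\Sigma$.

\item[(H2)] One end of $\Sigma$ is the exterior of a ball in $\RR^d$, on which $\TT$ and $\iota$ act orthogonally. There $\gamma-\delta$ and $N-1$ are $O(|x|^{2-d})$ and $\beta^A=O(|x|^{-d})$, each derivative gaining a power of $|x|^{-1}$. The mass $M$ is positive, where
\begin{equation}\label{mass}
16\pi M=\lim_{r\to\infty}\oint_{|x|=r}(\partial_j\gamma_{ij}-\partial_i\gamma_{jj})\,dS^i .
\end{equation}

\item[(H3)] Apart from this end and a compact set, $\Sigma$ consists of finitely many \emph{horizon ends}, each with a closed cross-section $B$. A \emph{nondegenerate} end is a collar $(0,1]\times B$ such that the metric $\gamma$, and $N$ and $K$, extend smoothly to $\{0\}\times B$, with $N=0$ there. A \emph{degenerate} end is a cylinder $[0,\infty)\times B$ on which $\gamma$ is uniformly equivalent to a product metric and has bounded first derivatives. Each horizon end is of one of these two types.
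\end{itemize}

In Boyer--Lindquist coordinates these conditions hold for the Kerr exterior with $|a|\le M$, the case $|a|=M$ being degenerate, and for all nonextremal Myers--Perry exteriors \cite{MP}. A \emph{black brane} is the product of a black hole with a flat manifold $Y$ of dimension $l\ge1$, either $\RR^l$ or a torus. We write $S$ for the slice, $\Sigma$ or $\Sigma\times Y$, and $n=\dim S$.

\begin{defi}\label{unstable}
A smooth solution $h$ of the linearized Einstein equations on $\RR\times S$ \emph{grows at rate $\lambda>0$} if there are a compact set $S_0\subset S$ and $c>0$ such that, for every smooth vector field $\xi$ on $\RR\times S$,
\[
\sup_{\{t\}\times S_0}\big(|h+\Lie_\xi g|+|\nabla(h+\Lie_\xi g)|\big)\ge ce^{\lambda t},\qquad t\ge1 .
\]
Norms refer to any $t$-independent Riemannian metric on $\RR\times S$. The background is \emph{exponentially unstable} if some solution with compactly supported Cauchy data grows at a positive rate.
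\end{defi}

The equations are Hamiltonian. With $z=(\gamma,\pi)$, $\pi^{ab}=\sqrt\gamma(K^{ab}-\gamma^{ab}\tr K)$, the constraint map is
\[
\Phi(z)=\Big(\frac1{\sqrt\gamma}\Big(|\pi|^2-\frac{(\tr\pi)^2}{n-1}\Big)-\sqrt\gamma\,R_\gamma,\ -2\dv\pi\Big).
\]
A stationary solution is a critical point of $\cH=\int(N,\beta)\cdot\Phi$ under compactly supported variations. Let $\cL$ be the Hessian of $\cH$ there. For perturbations $u=(q,p)$ of $(\gamma,\pi)$, set $\cJ(u_1,u_2)=(u_2,-u_1)$, $L=\cJ\cL$, and
\begin{equation}\label{forms}
\omega(u,u')=\int(q\cdot p'-q'\cdot p),\qquad
\cE(u,u')=\int\cL u\cdot u'=\omega(Lu,u').
\end{equation}
The quantity $\cE(u):=\cE(u,u)$ is the \emph{canonical energy}.

Gregory and Laflamme \cite{GL} found numerically that Schwarzschild branes are unstable, and Collingbourne \cite{C} constructed the growing mode rigorously for the five-dimensional string. Two conjectures grew out of the numerical discovery. Gubser and Mitra \cite{GM} proposed that a translation-invariant brane is dynamically unstable exactly when it is locally thermodynamically unstable. In vacuum the latter always holds, by scaling \cite{DFMRS}, so the conjecture asserts that all vacuum branes are unstable. Emparan and Myers \cite{EM} observed that a rapidly spinning Myers--Perry black hole in dimension $D\ge6$ resembles a brane near its axis, and conjectured that it is unstable too. This has strong numerical support \cite{DFMSE,DFMS,FMR}.

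The closest rigorous results are those of Hollands and Wald \cite{HW} and Prabhu and Wald \cite{PW}. The first show that a thermodynamically unstable vacuum brane has perturbations with $\cE<0$. Such perturbations cannot settle down to stationary ones, but no growth is obtained. The second show that a perturbation with $\cE<0$ grows exponentially \emph{if it is the time derivative of another}, that is, if it lies in the range of $L$. To our knowledge, this hypothesis has not been verified for any rotating solution. Here we settle both conjectures, the first for the branes defined above.

\begin{theo}\label{brane}
For every black hole there is $k_0>0$ such that the brane over it is exponentially unstable if $Y=\RR^l$, or if $Y$ is a flat torus on which $-\Delta$ has an eigenvalue in $(0,k_0^2)$. In particular, for every $|a|\le M$ the Kerr string is exponentially unstable on all sufficiently long circles.
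\end{theo}

\begin{theo}\label{ultra}
Let $D\ge6$ and $j\ge1$. There are $a_j,\lambda_j>0$ such that the $D$-dimensional singly spinning Myers--Perry black hole with horizon radius $r_+$ and spin $a>a_jr_+$ is exponentially unstable. Moreover, it has a $j$-dimensional space of smooth, compactly supported, axisymmetric data, each nonzero element of which generates a solution growing at rate $\lambda_j/r_+$.
\end{theo}

Zumbrun \cite{Z} treated a similar range obstruction. Solitary waves of Korteweg's model are critical points of $\cH_0+s\cQ$, where $\cH_0$ is the energy, $s$ the speed and $\cQ$ the momentum. The instability theorem of \cite{GSS} does not apply to them, because the skew operator in their equation is not onto. The $s$-derivative $v_*$ of the profile is a generalized zero mode, and
\begin{equation}\label{chain}
\cL v_*=-\delta\cQ,\qquad \langle\cL v_*,v_*\rangle=-d\cQ/ds=-m''(s),
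\end{equation}
where the critical value $m(s)$ is the moment of instability. Zumbrun's observation is that $m''$ is a pairing along the Jordan chain at the origin. It therefore carries dynamical information without any need to invert the skew operator on the whole space.

Formally, a black hole has the same structure. Consider the metrics $s^2g$, with the spatial coordinates rescaled so that the slices remain asymptotically Euclidean. The lapse at infinity is $s$, and plays the part of the speed. The conjugate charge is the mass, $\cQ=16\pi Ms^{d-2}$. Thus $m''(1)=16\pi(d-2)M$, and $v_*$ has negative energy. On the black hole itself $v_*$ is harmless, as it is for a stable soliton, because it changes conserved charges. On a brane the charges can flow along $Y$, so a slow modulation of $v_*$ is allowed.

We make this rigorous in two steps. Lemma \ref{pairing} is a version of \eqref{chain} in which $v_*$ is joined to a pure gauge perturbation at the horizon, at an arbitrarily small cost in energy. It leads to explicit, compactly supported solutions $u_0$ of the linearized constraints with $\cE(u_0)<0$. Lemma \ref{kinetic} shows that $\omega(u_0,\cdot)$ is then bounded by the kinetic energy, and this bound replaces the range condition. No Evans function is available, since the equations are not known to separate. We work instead with the real, gauge-invariant function $\omega(u_0,u(t))$.

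\begin{rem}\label{credit}
Several ingredients come from elsewhere. The long-wave modulation of a parameter derivative is due to \cite{HW}. The splitting of $\cE$ by the $t$--$\varphi$ reflection, and the positivity of its kinetic part in maximal gauge, are due to \cite{PW}; we reprove the latter in the form we need. The growth estimate is a logarithmic convexity argument of the kind used in \cite{LMP}. The membrane limit is that of \cite{EM}, and negative energy data were transplanted from a different limiting geometry in \cite{HI}.
\end{rem}

\section{Preliminaries}\label{prelim}

In this section the background is a black hole or a brane, and $\gamma$ is the metric of $S$. ``Invariant'' means $\TT$-invariant, and $a\odot b=\frac12(a\otimes b+b\otimes a)$. By (H1),
\begin{equation}\label{pi}
\pi=\phi_A\odot V^A,\qquad V^A=-N^{-1}\sqrt\gamma\,\nabla\beta^A,\qquad \tr K=0,\qquad R_\gamma=|K|^2 .
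\end{equation}

We recall some standard facts from the ADM formalism \cite{FM,Mo}. A metric perturbation $h$ determines Cauchy data $u(t)$ and a perturbation $\nu(t)$ of $(N,\beta)$. The linearized Einstein equations are
\begin{equation}\label{lin}
D\Phi\,u=0,\qquad \partial_tu=Lu+\cJ D\Phi^*\nu .
\end{equation}
The first says that the components of the linearized Einstein tensor $\delta G[h]$ with a normal index vanish. If $h$ is independent of $t$, but not necessarily a solution, then
\begin{equation}\label{offshell}
\cL u+D\Phi^*\nu=\big(N\sqrt\gamma\,\delta G[h]^{ab},\,0\big),
\end{equation}
where the tangential part of $\delta G$ is meant. This holds because the $\gamma$-derivative of the action is $-N\sqrt\gamma\,G^{ab}$. Finally, the data of $\Lie_\xi g$ are $\cJ D\Phi^*\nu_\xi$, where $\nu_\xi$ consists of the normal and tangential parts of $\xi$. They satisfy the linearized constraints, and
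\begin{equation}\label{gauge}
\omega(\cJ D\Phi^*\nu,v)=\int\nu\cdot D\Phi\,v=0
\end{equation}
whenever $D\Phi\,v=0$ and one of $\nu$, $v$ has compact support.

Let $\cV$ be the space of smooth, invariant solutions of $D\Phi\,u=0$ with compact support in $S$. Let $\cG\subset\cV$ consist of the $\cJ D\Phi^*\nu$ with $\nu$ smooth, invariant and compactly supported.

\begin{lem}\label{basic}
Each $u_0\in\cV$ is the data of a smooth invariant solution $h$ of \eqref{lin} whose support meets each slab $[-T,T]\times S$ in a compact set. We have $L\cV\subset\cV$ and $\cE(\cG,\cV)=0$. Along such a solution, $\cE(u(t))$ and $\omega(u(t),u(t+t_0))$ are independent of $t$, and
\begin{equation}\label{weak}
\frac d{dt}\,\omega(u(t),v)=\cE(u(t),v),\qquad v\in\cV .
\end{equation}
\end{lem}

\begin{proof}
By (H2) and (H3), the metric $N^{-2}\gamma$ is complete. Since $\beta$ is tangent to the compact orbits of $\TT$, the slices are Cauchy surfaces. The solution is therefore given by the usual harmonic gauge construction \cite[Section 3]{FH}, followed by averaging over $\TT$. Since $\partial_tu(0)\in\cV$, \eqref{lin} gives $Lu_0\in\cV$. Hence $\cE(u_0,w)=\omega(Lu_0,w)=0$ for $w\in\cG$. The remaining statements follow from \eqref{forms}, \eqref{lin}, \eqref{gauge} and the symmetry of $\cE$.
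\end{proof}

The map $(t,x)\mapsto(-t,\iota x)$ is an isometry of $g$. It acts on data by ${\cal R}(q,p)=(\iota^*q,-\iota^*p)$, which preserves $\cV$ and $\cE$ and reverses $\omega$. Let $\cV_\pm$ be the $\pm1$ eigenspaces of $\cal R$. They are $\cE$-orthogonal, and $\omega$ vanishes on each.

Call an invariant symmetric $2$-tensor \emph{polar} if it is even under $\iota$, and \emph{axial} if it is odd. Off the axes, split the tangent space into the orbit directions and their orthogonal complement. A polar tensor has no mixed components, and an axial tensor has only mixed components. For polar $q$, set
\begin{equation}\label{uq}
u[q]=(q,p[q]),\qquad p[q]=-(q^\sharp\phi_A)\odot V^A .
\end{equation}
This pair is smooth and $\cal R$-even, and it leaves each $\pi^{ab}\gamma_{bc}\phi_B^c$ unchanged to first order. For invariant data, the $\phi_B$ component of $\dv\pi$ is the divergence of this vector density. The components of the linearized momentum constraint orthogonal to the orbits vanish by parity. Therefore $D\Phi\,u[q]=(-\sqrt\gamma\,\cC q,\,0)$, where
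\begin{equation}\label{C}
\begin{aligned}
\cC q={}&\dv\dv q-\Delta\tr q-\mathrm{Ric}\cdot q\\
&+|K|^2\tr q-2K^{ac}K_c{}^bq_{ab}-2K\cdot p[q]/\sqrt\gamma .
\end{aligned}
\end{equation}
The first line is the linearized scalar curvature. We call $q$ \emph{admissible} if it is smooth, polar and compactly supported, with $\cC q=0$. In that case $u[q]\in\cV_+$.

On a nondegenerate end, let $\rho$ be the distance to $\{0\}\times B$, so that $N\le C\rho$. We shall use logarithmic cutoffs $\chi_T(\rho)$, equal to $0$ for $\rho\le e^{-2T}$ and to $1$ for $\rho\ge e^{-T}$, with
\begin{equation}\label{logcut}
|\rho\chi_T'|+|\rho^2\chi_T''|\le C/T .
\end{equation}

\begin{lem}\label{dense}
Let $H=-\Delta+|K|^2$. For every invariant $\tau\in C_c^\infty(S)$ there are invariant $f_i\in C_c^\infty(S)$ with $Hf_i\to\tau$ in $L^2(N\,dV)$.
\end{lem}

\begin{proof}
Let $\bar S$ be $S$ with the boundaries of the nondegenerate ends attached. The Friedrichs extension of $H$ in $L^2(dV)$ is nonnegative. It is injective, since a null vector would be constant and $S$ has infinite volume. Put $f=(H+\epsilon)^{-1}\tau$. By the spectral theorem, $Hf\to\tau$ in $L^2(dV)$ as $\epsilon\to0$, and hence also in $L^2(N\,dV)$.

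Each such $f$ lies in $H^1$, is smooth on $\bar S$, and vanishes on $\partial\bar S$. By (H2) and (H3), $\bar S$ is exhausted by compactly supported cutoffs with uniformly bounded gradient and Laplacian. We may thus assume that $f$ has compact support in $\bar S$. Since $f=O(\rho)$, \eqref{logcut} gives $|[H,\chi_T]f|\le C/(T\rho)$, so
\[
\int N\,|[H,\chi_T]f|^2\,dV\le \frac C{T^2}\int_{e^{-2T}}^{e^{-T}}\frac{d\rho}\rho=\frac CT .
\]
Hence $H(\chi_Tf)\to Hf$ in $L^2(N\,dV)$. Finally, average over $\TT$.
\end{proof}

\begin{lem}[cf.\ \cite{PW}]\label{kinetic}
Let $v\in\cV_-$. Then $\cE(v)\ge0$, and for every admissible $q$,
\begin{equation}\label{dual}
\omega(u[q],v)^2\le\tfrac12\,\cE(v)\int N^{-1}|q|^2\,dV .
\end{equation}
\end{lem}

\begin{proof}
First let $v=(q',p')$ be any smooth, invariant, compactly supported, $\cal R$-odd pair, not necessarily satisfying the constraints. Then $q'$ is axial and $p'$ is polar. Off the axes, $q'=2\gamma_{AB}\,b^A\odot d\varphi^B$, where the one-forms $b^A$ annihilate the orbits. The endomorphism $\Lambda=\phi_A\otimes b^A$ satisfies $\Lambda^2=0$ and $|\Lambda|\le|q'|$. Define a polar tensor $\hat p$ by
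\[
\sqrt\gamma\,\hat p=p'+\phi_A\odot\Lambda V^A .
\]
Then $|\hat p-p'/\sqrt\gamma|\le2|K||q'|$. Also $\sqrt\gamma\tr\hat p=\tr p'+q'\cdot\pi$, so $\tr\hat p=-(n-1)\tau$, where $\tau$ is the variation of $\tr K$. Since $q'\cdot p[q]=-q(\phi_A,\Lambda V^A)$,
\begin{equation}\label{omegahat}
\omega(u[q],v)=\int q\cdot\hat p\,dV .
\end{equation}

We claim that
\begin{equation}\label{lower}
\cE(v)\ge2\int N\big(|\hat p|^2-(n-1)\tau^2\big)\,dV .
\end{equation}
Both sides are continuous in the $H^1\times L^2$ norm on pairs supported in a fixed compact set. The axes have codimension at least two. Multiplying by logarithmic cutoffs in the distance to them, we may therefore assume that $v$ is supported off the axes.

As the background is a critical point, $\cE(v)$ is the second derivative of $\cH$ along any compactly supported variation with tangent $v$. We choose
\[
\gamma_\epsilon=\gamma\big((1+\epsilon\Lambda)\,\cdot\,,(1+\epsilon\Lambda)\,\cdot\,\big),\qquad
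\pi_\epsilon=(1-\epsilon\Lambda)^{\otimes2}(\pi+\epsilon\sqrt\gamma\,\hat p).
\]
The volume element is unchanged. The norm and trace of $\pi_\epsilon$ with respect to $\gamma_\epsilon$ are those of $\pi+\epsilon\sqrt\gamma\,\hat p$ with respect to $\gamma$, and $\pi\perp\hat p$. After integration by parts, the shift term of $\cH$ has density
\[
\pi_\epsilon\cdot\Lie_\beta\gamma_\epsilon=2(\pi+\epsilon\sqrt\gamma\,\hat p)(d\beta^A,\phi_A^\flat).
\]
This is independent of $\epsilon$, because $\hat p$ is polar. The metric $\gamma_\epsilon$ is obtained from $\gamma$ by replacing $d\varphi^A$ with $d\varphi^A+\epsilon b^A$. The Kaluza--Klein formula thus gives
\[
R_{\gamma_\epsilon}=R_\gamma-\tfrac14\epsilon^2\gamma_{AB}\,(db^A)_{ij}(db^B)^{ij},
\]
which contributes a nonnegative term to $\cE(v)$. This proves \eqref{lower}.

Now let $v\in\cV_-$. For invariant $f\in C_c^\infty(S)$, the normal deformation $\cJ D\Phi^*(f,0)$ lies in $\cG\cap\cV_-$. Adding it to $v$ changes neither $\cE(v)$ nor $\omega(u[q],v)$, and replaces $\tau$ by $\tau-Hf$. By Lemma \ref{dense}, $\int N\tau^2\,dV$ can be made arbitrarily small. The assertions now follow from \eqref{omegahat}, \eqref{lower} and the Cauchy--Schwarz inequality.
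\end{proof}

We can now state the instability criterion.

\begin{prop}\label{criterion}
Let $q$ be admissible, and suppose that $u_0=u[q]$ has energy $\cE(u_0)=-e<0$. Define $\lambda>0$ by
\begin{equation}\label{rate}
\lambda^2=2e\Big/\int N^{-1}|q|^2\,dV .
\end{equation}
Then there is a solution with data $u_0$ such that
\begin{equation}\label{sinh}
\omega(u_0,u(t))\ge e\,\lambda^{-1}\sinh\lambda t,\qquad t\ge0 .
\end{equation}
This solution grows at rate $\lambda$.
\end{prop}

\begin{proof}
Average the solution of Lemma \ref{basic} with its reflection, so that $u(-t)={\cal R}u(t)$. Write $u=u_++u_-$ with $u_\pm\in\cV_\pm$, and put $F(t)=\omega(u_+(t),u_-(t))$. Lemma \ref{basic} gives
\begin{equation}\label{double}
2F(t)=\omega(u(-t),u(t))=\omega(u_0,u(2t))
\end{equation}
and
\begin{equation}\label{virial}
F'=\cE(u_-)-\cE(u_+)=2\cE(u_-)+e,\qquad F(0)=0 .
\end{equation}

Complete $\cV_-$, modulo null vectors, in the inner product $\cE$. By \eqref{dual}, the functional $\omega(u_0,\cdot)$ is represented by a vector $\Xi_0$ with $\|\Xi_0\|^2\le e/\lambda^2$. This vector is nonzero, by \eqref{double} and \eqref{virial}. Set $\Xi(t)=\Xi_0+\int_0^tu_-$ and $\alpha=\|\Xi\|$. By \eqref{weak}, $\langle\Xi(t),v\rangle=\omega(u_+(t),v)$ for all $v\in\cV_-$. Hence
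\[
F=\langle\Xi,\Xi'\rangle=\alpha\alpha',\qquad F'=2\|\Xi'\|^2+e .
\]
In particular, $\alpha$ is strictly increasing for $t\ge0$.

Let $w=\alpha'/\alpha=F/\alpha^2\ge0$. By the Cauchy--Schwarz inequality,
\[
w'=F'/\alpha^2-2F^2/\alpha^4\ge e/\alpha^2 .
\]
Thus $w^2+e/\alpha^2$ is nondecreasing. With $\lambda_1^2=e/\alpha(0)^2\ge\lambda^2$, this reads $\alpha'^2\ge\lambda_1^2(\alpha^2-\alpha(0)^2)$. It follows that $\alpha\ge\alpha(0)\cosh\lambda_1t$ and $2F(t)\ge e\lambda_1^{-1}\sinh2\lambda_1t$. Since $\lambda^{-1}\sinh\lambda t$ increases with $\lambda$, \eqref{double} yields \eqref{sinh}.

By \eqref{gauge}, the left side of \eqref{sinh} is unchanged when any $\Lie_\xi g$ is added to $h$. It is bounded by a fixed multiple of the supremum in Definition \ref{unstable}, with $S_0$ the support of $q$.
\end{proof}

\section{Energy calculations}\label{s:energy}

Fix a black hole $g$ with slice $(\Sigma,\gamma)$. The brane metrics are now written $\hat g=g+dy^2$ and $\hat\gamma=\gamma+dy^2$. Until Section \ref{s:ultra}, the symbols $z$, $\Phi$, $\cL$, $\cC$ and $\cE$ refer to the brane. ``Near the horizon'' means outside some compact part of the horizon ends.

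\subsection{The generalized zero mode}

Choose a smooth invariant function $\psi$ on $\Sigma$, equal to $0$ near the horizon and to $1$ outside the horizon ends, such that
\begin{equation}\label{I}
I:=2d(d-1)\int_\Sigma N|\nabla\psi|^2\,dV-16\pi(d-2)M<0 .
\end{equation}
This is possible. On a nondegenerate end take $\chi_T$, and on a degenerate end take a cutoff varying over a length $T$. In both cases the integral is $O(1/T)$, and averaging over $\TT$ does not increase it.

Next choose a vector field $X$ on $\Sigma$, invariant under $\TT$ and $\iota$ and vanishing near the horizon, with
\begin{equation}\label{X}
\dv X=d\,\psi,\qquad X=x\cdot\partial+X',\quad X'=O(|x|^{3-d})\ \text{ at infinity},
\end{equation}
and with the corresponding decay of derivatives. To construct it, cut off $x\cdot\partial$ to the asymptotically flat end. The resulting error in the first equation vanishes near the horizon and is $O(|x|^{2-d})$. Split this error into a compactly supported function of integral zero and a function supported in that end. The first is the divergence of a compactly supported field, since $\Sigma$ is connected. The second is the divergence of a radial field of size $O(|x|^{3-d})$, found by integrating outward along rays. Then average over $\TT$ and $\iota$.

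Consider the stationary, $y$-independent perturbation
\[
h_*=2\psi g-\Lie_Xg+2(d-1)(1-\psi)\,dy_1^2
\]
of $\hat g$. Where $\psi=1$, it is the derivative of the scaling family. Near the horizon, it is a dilation of $y_1$. By \eqref{pi}, its data $v_*=(q_*,p_*)$ and its lapse and shift perturbation are
\begin{equation}\label{vstar}
\begin{gathered}
q_*=2\psi\gamma-\Lie_X\gamma+2(d-1)(1-\psi)\,dy_1^2,\qquad
p_*=(d-1-2\psi)\pi-\Lie_X\pi,\\
\nu_*=(\psi N-XN,\ -[X,\beta]).
\end{gathered}
\end{equation}
At infinity, $q_*=O(|x|^{2-d})$ and $p_*=O(|x|^{-d})$. The following is the rigorous form of \eqref{chain}.

\begin{lem}\label{pairing}
$\cL v_*$ vanishes near the horizon, and $\int_\Sigma\cL v_*\cdot v_*=I$.
\end{lem}

\begin{proof}
Up to pure gauge terms, $h_*$ is $2\psi(g-(d-1)dy_1^2)$. Its linearized Ricci tensor is $-\Box\psi\,(g-(d-1)dy_1^2)$, which has trace $-2\Box\psi$. Hence
\[
\delta G[h_*]=\Box\psi\,\big((d-1)\,dy_1^2+dy^2\big),\qquad N\Box\psi=\dv(N\nabla\psi).
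\]
In particular $D\Phi\,v_*=0$. By \eqref{offshell}, $\cL v_*$ vanishes near the horizon, and
\[
\int_\Sigma\cL v_*\cdot v_*=2d(d-1)\int_\Sigma(1-\psi)\dv(N\nabla\psi)\,dV-\int_\Sigma D\Phi^*\nu_*\cdot v_* .
\]
The first term equals $2d(d-1)\int N|\nabla\psi|^2\,dV$.

In the second term we integrate by parts. Since $D\Phi\,v_*=0$ and $\nu_*$ vanishes near the horizon, only a flux at infinity remains. The lapse part of $\nu_*$ is $1+O(|x|^{2-d})$ and its shift part is $O(|x|^{1-d})$. Therefore
\[
\int_\Sigma D\Phi^*\nu_*\cdot v_*=\lim_{r\to\infty}\oint_{|x|=r}\big(\partial_j(q_*)_{ij}-\partial_i(q_*)_{jj}\big)\,dS^i .
\]
For large $|x|$,
\[
(q_*)_{ij}=-x\cdot\partial\gamma_{ij}-\partial_iX'_j-\partial_jX'_i+O(|x|^{4-2d}).
\]
The $X'$ terms have zero flux by Stokes' theorem, and the flux of the remainder tends to zero. Let $\mu(r)$ be the integral in \eqref{mass}. The tensor $\gamma_{ij}(x/s)$ has flux $s^{d-2}\mu(r/s)$, so $-x\cdot\partial\gamma_{ij}$ has flux $(d-2)\mu(r)-r\mu'(r)$. The constraint $R_\gamma=|K|^2$ gives $\partial_i\partial_j\gamma_{ij}-\partial_i\partial_i\gamma_{jj}=O(|x|^{2-2d})$, whence $\mu'(r)=O(r^{1-d})$. The limit is thus $16\pi(d-2)M$.
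\end{proof}

\subsection{Construction of the test data}

For an invariant function $f$ on $\Sigma$ and a function $\zeta$ on $Y$, put
\[
T[f,\zeta]=f\,\big((\Delta\zeta)\,\gamma-(d-1)\nabla^2\zeta\big).
\]
This tensor is polar, and
\[
\tr T=f\Delta\zeta,\qquad \dv\dv T=\Delta f\,\Delta\zeta-(d-1)f\Delta^2\zeta,\qquad p[T]=-(f\Delta\zeta)\,\pi .
\]
The last two terms of \eqref{C} cancel each other. So do the preceding two, because $R_\gamma=|K|^2$. For a tensor $X^\flat\odot d\eta$, with $\eta$ a function on $Y$, only the first term of \eqref{C} is present. Thus
\begin{equation}\label{inverse}
\cC\,T[f,\zeta]=-d\,f\,\Delta^2\zeta,\qquad \cC(X^\flat\odot d\eta)=(\dv X)\,\Delta\eta .
\end{equation}
No derivative of $f$ appears on the right. This lets us correct errors in the constraint without enlarging supports.

Given $\theta\in C_c^\infty(Y)$, let $\zeta=\Delta\theta$ and $\eta=\Delta\zeta$, and set
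\[
q^0=2T[\psi,\zeta]+2X^\flat\odot d\eta,\qquad W^0=(d-1)\nabla\zeta-\eta X .
\]
By \eqref{X} and \eqref{inverse}, $\cC q^0=0$. The tensor $q^0$ vanishes near the horizon. It does not decay at infinity, but it is asymptotically pure gauge there, since
\begin{equation}\label{regauge}
q^0+\Lie_{W^0}\hat\gamma=\eta\,(2\psi\gamma-\Lie_X\gamma)+2(d-1)(1-\psi)\nabla^2\zeta .
\end{equation}

Fix a smooth $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $k>0$ let $\chi=\chi_0(k|x|)$, extended by $1$ to the rest of $\Sigma$. Put
\[
W=\chi W^0,\qquad q^1=\chi\,(q^0+\Lie_{W^0}\hat\gamma)-\Lie_W\hat\gamma .
\]
Let $A_k=\{1\le k|x|\le2\}$. Then $q^1$ equals $q^0$ on the inner side of $A_k$ and vanishes on the outer side. So $q^1$ has compact support, and $\cC q^1$ is supported in $A_k\times Y$.

We claim that
\begin{equation}\label{error}
\cC q^1=f_k(x)\,\eta(y),\qquad |\nabla^if_k|\le C_ik^{d+i},
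\end{equation}
with $f_k$ invariant, supported in $A_k$ and independent of $\theta$. On $A_k$ we have $\psi=1$, and $2\gamma-\Lie_X\gamma$ is a trace-free tensor on $\Sigma$. The first term of $q^1$ therefore contributes $\eta\,\cC(\chi(2\gamma-\Lie_X\gamma))$, whose coefficient is $O(k^d)$. For the term $\Lie_W\hat\gamma$, the linearized scalar curvature is $W(R_\gamma)=-\eta\chi X(|K|^2)$. The second line of \eqref{C} involves only the $\Sigma$-block and the trace of $\Lie_W\hat\gamma$, which are
\[
-\eta\,\Lie_{\chi X}\gamma\qquad\text{and}\qquad 2\eta\,\big((d-1)\chi-\dv(\chi X)\big).
\]
All these contributions are $\eta$ times functions of $x$ of size $O(k^{2d})$. Each derivative gains a factor $k$, and \eqref{error} follows.

Since $\Delta^2\theta=\eta$, \eqref{inverse} and \eqref{error} show that
\begin{equation}\label{test}
q_\theta:=q^1+T[f_k/d,\theta]
\end{equation}
is admissible.

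\subsection{Calculation of the energy}

For fixed $k$, the map $\theta\mapsto u[q_\theta]$ is a differential operator in $y$ that commutes with Euclidean motions of $y$. After integration over $\Sigma$, the energy is a quadratic differential form in $\theta$ with constant, $O(l)$-invariant symbol. So there is a real polynomial $P_k$, the same for $\RR^l$ and for all flat $l$-tori, such that
\begin{equation}\label{poly}
\cE(u[q_\theta])=\int_Y\theta\,P_k(-\Delta)\theta\,dy .
\end{equation}

\begin{prop}\label{negative}
There is $k_0>0$ such that $P_k(k^2)<0$ for $0<k<k_0$.
\end{prop}

\begin{proof}
Take for $Y$ a rectangular torus with period $2\pi/k$ in $y_1$, and let $\theta=k^{-4}\cos ky_1$. Then $\eta=\cos ky_1$ and $\nabla^2\zeta=\eta\,dy_1^2$. The other $y$-directions play no part, so $k_0$ will not depend on $l$. Write
\[
u=u[q_\theta],\qquad w=\Lie_Wz=\cJ D\Phi^*(0,W),\qquad \tilde u=u+w .
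\]

We first change gauge. Applying \eqref{offshell} to $\Lie_W\hat g$ gives
\[
Lw=-\cJ D\Phi^*(WN,[W,\beta]).
\]
Near the horizon $W=(d-1)\nabla\zeta$, so $(WN,[W,\beta])$ has compact support. Also $Lu\in\cV$ and $D\Phi\,\tilde u=0$. Two applications of \eqref{gauge} give
\begin{equation}\label{switch}
\cE(u)=\omega(Lu,u)=\omega(Lu,\tilde u)=\omega(L\tilde u,\tilde u)=\int\cL\tilde u\cdot\tilde u .
\end{equation}
The last integrand vanishes on a neighborhood of the horizon that is independent of $k$.

Outside that neighborhood, let $r\ge1$ be a function equal to $|x|$ for large $|x|$. On invariant tensors, $\Lie_\beta$ is an operator of order zero with coefficients $O(r^{-d})$. By (H2), every invariant pair therefore satisfies
\begin{equation}\label{pointwise}
|\cL(q,p)\cdot(q,p)|\le C\big(|\nabla^2q|+r^{-1}|\nabla q|+r^{-2}|q|\big)|q|+C|p|^2 ,
\end{equation}
and derivatives in $\cL$ fall only on $q$.

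On the inner side of $A_k$ we have $\tilde u=\eta v_*$. For the metric part this is \eqref{regauge}. For the momentum part, note that
\[
p[q^0]=-2\psi\eta\,\pi,\qquad \Lie_{W^0}\pi=\eta\,\big((d-1)\pi-\Lie_X\pi\big),
\]
and compare with \eqref{vstar}. In this region the integrand of \eqref{switch} differs from $\eta^2\cL v_*\cdot v_*$ by terms in which derivatives fall on $\eta$. These are $O(kr^{3-2d}+k^2r^{4-2d})$, and their integral over $\{r\le1/k\}$ is $O(k|\log k|)$.

On $A_k$, the metric part of $\tilde u$ is $\tilde q=\chi\eta q_*+T[f_k/d,\theta]$. By \eqref{error}, $|\nabla^i\tilde q|\le Ck^{d-2+i}$ for $i\le2$. There we also have $|W|\le C/k$ and $|\nabla W|+|q_\theta|\le C$, so the momentum part $p[q_\theta]+\Lie_W\pi$ is $O(k^d)$. By \eqref{pointwise}, the integral over $A_k$ is $O(k^{d-2})$. The same bound holds for the integral of $\cL v_*\cdot v_*$ over $\{r\ge1/k\}$. On the outer side of $A_k$, $\tilde u=0$.

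These estimates are uniform in $y$, and $\eta^2$ has mean $1/2$. By Lemma \ref{pairing},
\[
\cE(u)=\big(I+O(k|\log k|)\big)\int_Y\eta^2\,dy .
\]
The conclusion follows from \eqref{I} and \eqref{poly}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{brane}]
If $Y$ is a torus, take for $\theta$ an eigenfunction of $-\Delta$ with eigenvalue $k^2\in(0,k_0^2)$. If $Y=\RR^l$, fix $k\in(0,k_0)$ and a nonzero $\chi_1\in C_c^\infty((1,2))$, and take
\begin{equation}\label{radial}
\theta(y)=\chi_1(|y|/\ell)\cos k|y| .
\end{equation}
Then $\|P_k(-\Delta)\theta-P_k(k^2)\theta\|_{L^2}=O(\ell^{-1})\|\theta\|_{L^2}$, and we choose $\ell$ large. In both cases $\cE(u[q_\theta])<0$ by \eqref{poly}, and Proposition \ref{criterion} applies.
\end{proof}

\subsection{Proof of Theorem \ref{ultra}}\label{s:ultra}

By scaling we may take $r_+=1$. The singly spinning Myers--Perry metric is then
\begin{align*}
g_a={}&-dt^2+\frac{1+a^2}{r^{D-5}\varrho^2}\,(dt-a\sin^2\vartheta\,d\varphi)^2+\frac{\varrho^2}{\Delta_a}\,dr^2+\varrho^2d\vartheta^2\\
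&+(r^2+a^2)\sin^2\vartheta\,d\varphi^2+r^2\cos^2\vartheta\,d\Omega_{D-4}^2,
\end{align*}
where $r>1$, $0\le\vartheta\le\pi/2$, and
\[
\varrho^2=r^2+a^2\cos^2\vartheta,\qquad \Delta_a=r^2+a^2-(1+a^2)r^{5-D}.
\]
The root $r=1$ of $\Delta_a$ is simple. Thus $g_a$ is a black hole with a nondegenerate horizon, and we take for $\TT$ the circle of $\varphi$-rotations. Objects belonging to $g_a$ carry the subscript $a$.

Following \cite{EM}, set $\sigma=a\sin\vartheta$ and let $a\to\infty$. For $(r,\sigma)$ in compact subsets of $(1,\infty)\times(0,\infty)$, the metric converges in $C^\infty$ to
\[
g_\infty=-(1-r^{5-D})\,dt^2+\frac{dr^2}{1-r^{5-D}}+r^2d\Omega_{D-4}^2+d\sigma^2+\sigma^2d\varphi^2 .
\]
This is the Schwarzschild brane with $d=D-3\ge3$, $Y=\RR^2$ and $\sigma=|y|$.

In the construction \eqref{test} for $g_\infty$, choose $\psi$ and $X$ radial. Take $j$ functions of the form \eqref{radial}, with disjoint supports and with each $\ell$ large. The resulting tensors have disjoint supports, so they span a $j$-dimensional space $\cal N$ on which $\cE_\infty(u_\infty[q])$ is negative definite. Its elements are invariant under $O(d)\times O(2)$, and hence are polar for $g_a$. They are supported over a fixed open rectangle $\cal O$ with compact closure in $(1,\infty)\times(0,\infty)$. It remains to restore the constraint.

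\begin{lem}\label{transplant}
For large $a$ there is a linear map $q\mapsto q_a$ from $\cal N$ to the tensors admissible for $g_a$ and supported over $\cal O$, such that $q_a\to q$ in $C^\infty$ as $a\to\infty$.
\end{lem}

\begin{proof}
Since $g_a$ is a critical point of its Hamiltonian, every compactly supported polar $q'$ satisfies
\begin{equation}\label{coker}
\int N_a\,\cC_aq'\,dV_a=0 .
\end{equation}
Over $\cal O$, the slice is a warped product with two fibers. One is a circle, of dimension $m_1=1$ and radius $R_1=|\partial_\varphi|$. The other is a sphere, of dimension $m_2=D-4$ and radius $R_2=r\cos\vartheta$. Let $\Pi_i$ be the part of $\gamma_a$ along the $i$th fiber, and put
\[
\Gamma_i=\Pi_i-\frac{m_i}{D-2}\,\gamma_a,\qquad\text{so that}\qquad \Gamma_i-(\tr\Gamma_i)\gamma_a=\Pi_i .
\]
For $f\in C_c^\infty({\cal O})$, the first two terms of $\cC_a(f\Gamma_i)$ add up to $\dv\dv(f\Pi_i)$. Moreover $\dv(f\Pi_i)=-m_if\,\nabla\log R_i$. Consequently
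\[
N_a\,\cC_a(f\Gamma_i)=-\dv(fU_i)+c_if,\qquad U_i=m_iN_a\nabla\log R_i,
\]
with $c_i$ a function of $(r,\sigma)$. Since \eqref{coker} holds for every $f$, we have $c_i=0$.

Write $dV_a$ as $v_a\,dr\,d\sigma$ times the standard measure on the fibers. For $q\in\cal N$, let $E_a=v_aN_a\,\cC_aq$. This function of $(r,\sigma)$ is supported in a fixed compact subset of $\cal O$. It has integral zero by \eqref{coker}. It tends to zero in $C^\infty$, because $\cC_\infty q=0$.

Fix a smooth function $b(r)$ of integral one, compactly supported in the $r$-interval of $\cal O$. With $\bar E_a(\sigma)=\int E_a\,dr$, set
\[
\Theta^r=\int_{1}^r(E_a-b\bar E_a)\,dr',\qquad \Theta^\sigma=b(r)\int_{0}^\sigma\bar E_a\,d\sigma' .
\]
Then $\Theta$ has compact support in $\cal O$, tends to zero in $C^\infty$, and satisfies $\partial_r\Theta^r+\partial_\sigma\Theta^\sigma=E_a$.

As $a\to\infty$, we have $R_1\to\sigma$ and $R_2\to r$. The fields $U_1,U_2$ therefore converge to a frame on the closure of $\cal O$. So for large $a$ we can write $\Theta=v_a(f_1U_1+f_2U_2)$, with $f_i\in C_c^\infty({\cal O})$ tending to zero in $C^\infty$. The tensor $q_a=q+f_1\Gamma_1+f_2\Gamma_2$ is polar, depends linearly on $q$, and satisfies $\cC_aq_a=0$.
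\end{proof}

\begin{proof}[Proof of Theorem \ref{ultra}]
The backgrounds converge in $C^\infty$ over $\cal O$. By Lemma \ref{transplant}, the quadratic forms
\[
q\mapsto\cE_a(u_a[q_a]),\qquad q\mapsto\int N_a^{-1}|q_a|^2\,dV_a
\]
on the finite-dimensional space $\cal N$ converge to those of $g_\infty$. The first limit is negative definite and the second is positive definite. For large $a$, the map $q\mapsto q_a$ is therefore injective, every nonzero $q_a$ has negative energy, and the rate \eqref{rate} is bounded below by some $\lambda_j>0$ independent of $a$ and $q$. Proposition \ref{criterion} completes the proof.
\end{proof}

\section{Remarks on the remaining cases}\label{s:remarks}

Our results are linear and concern the initial value problem. We have not constructed separated modes, nor proved nonlinear instability. The constants $k_0$ and $a_1$ come from limiting arguments, so the thresholds computed numerically in \cite{GL,DFMSE,DFMS} are not recovered.

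Axisymmetry is essential in Lemma \ref{kinetic}. The method therefore says nothing about bar-mode instabilities, or about the Gregory--Laflamme instability of thin black rings, which breaks the rotational symmetry along the ring. Fat black rings, on the other hand, are expected to have an axisymmetric instability \cite{FMR}. By Proposition \ref{criterion}, a single admissible tensor of negative energy would establish it.

\begin{thebibliography}{DFMRS}

\bibitem[C]{C} S. C. Collingbourne, {\it The Gregory--Laflamme instability of the Schwarzschild black string exterior}, J. Math. Phys. 62 (2021), 032502.

\bibitem[DFMRS]{DFMRS} O. J. C. Dias, P. Figueras, R. Monteiro, H. S. Reall, and J. E. Santos, {\it An instability of higher-dimensional rotating black holes}, JHEP 05 (2010), 076.

\bibitem[DFMS]{DFMS} O. J. C. Dias, P. Figueras, R. Monteiro, and J. E. Santos, {\it Ultraspinning instability of rotating black holes}, Phys. Rev. D 82 (2010), 104025.

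\bibitem[DFMSE]{DFMSE} O. J. C. Dias, P. Figueras, R. Monteiro, J. E. Santos, and R. Emparan, {\it Instability and new phases of higher-dimensional rotating black holes}, Phys. Rev. D 80 (2009), 111701.

\bibitem[EM]{EM} R. Emparan and R. C. Myers, {\it Instability of ultra-spinning black holes}, JHEP 09 (2003), 025.

\bibitem[FH]{FH} C. J. Fewster and D. S. Hunt, {\it Quantization of linearized gravity in cosmological vacuum spacetimes}, Rev. Math. Phys. 25 (2013), 1330003.

\bibitem[FMR]{FMR} P. Figueras, K. Murata, and H. S. Reall, {\it Black hole instabilities and local Penrose inequalities}, Class. Quantum Grav. 28 (2011), 225030.

\bibitem[FM]{FM} A. E. Fischer and J. E. Marsden, {\it The initial value problem and the dynamical formulation of general relativity}, in General Relativity: An Einstein Centenary Survey, Cambridge Univ. Press, 1979.

\bibitem[GL]{GL} R. Gregory and R. Laflamme, {\it Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993), 2837--2840.

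\bibitem[GSS]{GSS} M. Grillakis, J. Shatah, and W. Strauss, {\it Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. 74 (1987), 160--197.

\bibitem[GM]{GM} S. S. Gubser and I. Mitra, {\it The evolution of unstable black holes in anti-de Sitter space}, JHEP 08 (2001), 018.

\bibitem[HI]{HI} S. Hollands and A. Ishibashi, {\it Instabilities of extremal rotating black holes in higher dimensions}, Comm. Math. Phys. 339 (2015), 949--1002.

\bibitem[HW]{HW} S. Hollands and R. M. Wald, {\it Stability of black holes and black branes}, Comm. Math. Phys. 321 (2013), 629--680.

\bibitem[LMP]{LMP} G. Laval, C. Mercier, and R. Pellat, {\it Necessity of the energy principles for magnetostatic stability}, Nucl. Fusion 5 (1965), 156--158.

\bibitem[Mo]{Mo} V. Moncrief, {\it Decompositions of gravitational perturbations}, J. Math. Phys. 16 (1975), 1556--1560.

\bibitem[MP]{MP} R. C. Myers and M. J. Perry, {\it Black holes in higher dimensional space-times}, Ann. Physics 172 (1986), 304--347.

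\bibitem[PW]{PW} K. Prabhu and R. M. Wald, {\it Black hole instabilities and exponential growth}, Comm. Math. Phys. 340 (2015), 253--290.

\bibitem[Z]{Z} K. Zumbrun, {\it A sharp stability criterion for soliton-type propagating phase boundaries in Korteweg's model}, Z. Anal. Anwend. 27 (2008), 11--30.

\end{thebibliography}

\end{document}
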